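\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\bf C}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cI}{{\mathcal I}}
\begin{document}

\title{A finiteness theorem for higher normality in small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A subvariety $X$ of $\bP^N$ is $t$-normal when the hypersurfaces of
degree $t$ cut out a complete linear system on it. Hartshorne's
conjecture [Ha] predicts this for every $t$ if $X$ is smooth of
dimension greater than $2N/3$. In lower dimension there are
exceptions, and the problem is to control them.

Smooth varieties of codimension two and dimension at least three are
$1$-normal [Za]. Peskine and Van de Ven conjectured that the Palatini
scroll is the only smooth threefold in $\bP^5$ which is not $2$-normal,
see [DMS]. The known normality theorems require either that $N$ is
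large compared with $t$ ([Ra], [PLS], [Ein], [A-O], [Br]), or that $t$
is large compared with the degree (for instance [Kw]). They leave open
whether, for a given $t$, the exceptions in codimension two form
finitely many families.

We show that they do, for every $t$ and in every dimension at least
three. Their degree is bounded by a polynomial in $t$. The main step is
Theorem 2.2, which holds whenever the dimension exceeds the
codimension: a smooth variety which is not $t$-normal lies on a
hypersurface of bounded degree.

\section{Statement and Results}

We work over $\C$. Let $X\subset\bP^N$ be smooth and connected, of
dimension $n\geq 1$, codimension $r\geq 2$ and degree $d$. We write $H$
for the hyperplane class, $\cN$ for the normal bundle and $s(X)$ for the
least degree of a hypersurface containing $X$. Projection shows that
$s(X)\leq d$. For a class $\alpha$ of codimension $j$ on $X$ put
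$\deg\alpha=\alpha H^{n-j}$.

We call a section of $\cO_X(t)$ a {\it form} if it is the restriction
of a homogeneous polynomial. Thus $X$ is $t$-normal if all these
sections are forms, that is, if $H^1(\bP^N,\cI_X(t))=0$. This always
holds for $t\leq 0$.
\medskip

{\bf Theorem 2.1 :} {\it There is an absolute constant $C$ with the
following property. If $r=2$, $n\geq 3$ and $X$ is not $t$-normal, then
$$d\leq C\,t^{12}\ .$$}

In particular, for each $t$ the smooth threefolds in $\bP^5$ which are
not $t$-normal form finitely many families.
\bigskip

In arbitrary codimension we have
\smallskip

{\bf Theorem 2.2 :} {\it For every $N$ there is a constant $C_N$ with
the following property. If $n>r$ and $X\subset\bP^N$ is not $t$-normal,
then
$$s(X)\leq C_N\,t^{r+1}\ .$$}

{\bf Remark 2.3 :} Both bounds must grow with $t$. The Palatini scroll
$X$ has degree $7$ and a resolution
$$0\to\cO^4\to\Omega_{\bP^5}(2)\to\cI_X(4)\to 0\ .$$
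Its inverse image under a map $\bP^5\to\bP^5$ given by general forms of
degree $e$ is a smooth threefold with $d=7e^2$ and $s=4e$ which is not
$2e$-normal.

In theorem 2.2 one cannot bound $d$ itself. The Grassmannian of lines
in $\bP^5$ projects isomorphically from $\bP^{14}$ to $\bP^{13}$. The
smooth hypersurface sections of large degree of the image have $n=7$,
$r=6$ and are not $1$-normal.
\bigskip

We first explain why theorem 2.2 implies theorem 2.1. As in the work of
Ellingsrud and Peskine [E-P], this amounts to a study of the varieties
on a hypersurface of given degree.
\medskip

{\bf Lemma 2.4 :} {\it Let $t$ be the least integer for which $X$ is
not $t$-normal, and suppose that $g\in H^0(\cO_X(t))$ is not a form.
Then the restriction of $g$ to a general hyperplane section is not a
form.}
\medskip

{\it Proof:} Let $x=0$ be the hyperplane. If the restriction were a
form, we would have $g=P+xg'$ with $P$ a form and
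$g'\in H^0(\cO_X(t-1))$. But $g'$ is a form by the choice of $t$.
$\hfill\Box$
\bigskip

{\bf Ellia-Franco-Gruson Lemma [EFG, Lemma 1.2]} {\it Let
$X\subset\bP^5$ be a smooth threefold of degree $d$ and sectional genus
$\pi$. Suppose that $X$ lies on a hypersurface of degree $s$, but not
in its singular locus. Then
$$d(s^2-4s+d)-s(2\pi-2)\leq s(s-1)^3\ .$$}

{\bf Proposition 2.5 :} {\it Let $X\subset\bP^5$ be a smooth threefold
which is not $t$-normal, and let $s=s(X)$. Then
$$d\leq s(t+1)+\tfrac12\, s(s-1)^3\ .$$}

{\it Proof:} Let $\Sigma\supset X$ be a hypersurface of degree $s$. As
$s$ is minimal, $\Sigma$ is integral and $X$ is not contained in its
singular locus. With
$$G=1+\frac d2\Bigl(\frac ds+s-4\Bigr)$$
the preceding lemma reads $\pi\geq G-\frac12(s-1)^3$. So it suffices to
prove
\begin{equation}
\pi\leq G-\Bigl(\frac ds-t-1\Bigr)\ .
\end{equation}

Let $Z\subset\bP^3$ be a general curve section of $X$. By lemma 2.4 it
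fails to be $t'$-normal for some $t'\leq t$. Lowering $t$ strengthens
(1), so we may assume that $t$ is the least such integer for $Z$. Choose
$g\in H^0(\cO_Z(t))$ which is not a form. A general plane meets $Z$ in
a set $\Gamma$ of $d$ points and $\Sigma$ in an integral curve $D$. Let
$J\subset\cO_D$ be the ideal of $\Gamma$. There are exact sequences
\begin{equation}
0\to H^1(\bP^2,\cI_\Gamma(j))\to H^1(J(j))\to H^1(\cO_D(j))\to 0\ .
\end{equation}
By lemma 2.4, $g$ defines a non-zero class $\bar g$ in
$H^1(\cI_\Gamma(t))$.

We use the numerical character of Gruson and Peskine [G-P]. Let
$p:D\to\bP^1$ be the projection from a point outside $D$. Then
$$p_*\cO_D=\bigoplus_{i=0}^{s-1}\cO(-i)\ ,\qquad
p_*J=\bigoplus_{i=0}^{s-1}\cO(-n_i)\ ,$$
where $1\leq n_0\leq\ldots\leq n_{s-1}$ and $\sum(n_i-i)=d$. We have
$n_{i+1}\leq n_i+1$. Otherwise the map $p_*J\to p_*J(1)$ given by the
third coordinate would preserve the sum of the first $i+1$ summands.
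This is impossible, because the generic fibre of $p_*J$ is
one-dimensional over the field $\C(D)$.

Hence $n_i-i$ is non-increasing and $n_0\geq d/s$. Summing the
inequalities $(n_i-n_k)^2\leq(i-k)^2$ also gives
$\sum(n_i^2-i^2)\leq d(d/s+s-1)$. From (2) we obtain
$$\sum_{j\geq1}h^1(\cI_\Gamma(j))
=1+\frac12\sum_i(n_i^2-i^2)-\frac{3d}2\ \leq\ G\ .$$

Let $V_j$ be the image of $H^0(\cO_Z(j))$ in $H^0(\cO_\Gamma(j))$. By
Riemann-Roch,
$$\pi=\sum_{j\geq 1}(d-\dim V_j)\ .$$
Since $V_j$ contains the forms, $d-\dim V_j\leq h^1(\cI_\Gamma(j))$.
This inequality is strict for $t\leq j\leq n_0-2$. Indeed, by Serre
duality no non-zero element of $H^1(\bP^1,\cO(t-n_i))$ is then
annihilated by all binary forms of degree $j-t$, so that $\bar g$ has a
non-zero multiple in degree $j$. There are at least $d/s-t-1$ such
values of $j$, and (1) follows.
$\hfill\Box$
\bigskip

For theorem 2.1, lemma 2.4 reduces us to the case $n=3$. There theorem
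2.2 gives $s(X)\leq C_5t^3$, and proposition 2.5 gives the asserted
bound on $d$.
\bigskip

Our next aim is an algebraic equation of low degree for an arbitrary
section of $\cO_X(t)$. We rely on the following refinement of a result
of Chardin and Philippon [C-P], stated here in homogeneous form.
\medskip

{\bf Walsh's Theorem [Wa, Theorem 1.3]} {\it For every $N$ there is an
integer $\ell$ such that each irreducible variety in $\bP^N$ of
codimension $r$ and degree $d$ is a component of the zero set of $r$
homogeneous polynomials, the product of whose degrees is at most
$\ell d$.}
\bigskip

It yields an analogue of Halphen's genus bound in any codimension.
\medskip

{\bf Lemma 2.6 :} {\it There is a constant $K_N$ such that, for
$n\geq r-1$,
$$\deg c_{r-1}(\cN)\leq K_N\,\frac{d^2}{s(X)}\ .$$}

{\it Proof:} Take $F_1,\ldots,F_r$ as in Walsh's theorem, of degrees
$m_1\leq\ldots\leq m_r$. Let $(A,\mathfrak m)$ be the local ring of
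$\C^{N+1}$ at the generic point of the cone over $X$. By the refined
B\'ezout theorem [Fu, 12.3], the length of $A/(F_1,\ldots,F_r)$ is at
most $\ell$. Therefore $\mathfrak m^\ell\subset(F_1,\ldots,F_r)$.

We construct homogeneous polynomials $G_1,\ldots,G_r$, of degrees
$e_j\leq(1+\ell)^{j-1}m_j$, which form a regular system of parameters
of $A$. Suppose that $G_1,\ldots,G_{j-1}$ have been found. The quotient
$(\bar A,\bar{\mathfrak m})$ of $A$ by them is regular of dimension
$r-j+1$. Some $F_i$ with $i\leq j$ has order at most $\ell$ in
$\bar A$. If not, Nakayama's lemma would give
$\bar{\mathfrak m}^\ell\subset(F_{j+1},\ldots,F_r)$, against Krull's
theorem.

Number the variables so that the Jacobian determinant of
$G_1,\ldots,G_{j-1}$ with respect to $x_1,\ldots,x_{j-1}$ is a unit in
$A$. The remaining variables $x_k$ are then local coordinates on
$G_1=\ldots=G_{j-1}=0$. Up to a unit, the partial derivatives in these
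coordinates are the operators
$$P\ \longmapsto\
\frac{\partial(G_1,\ldots,G_{j-1},P)}{\partial(x_1,\ldots,x_{j-1},x_k)}\ .$$
They preserve homogeneity and raise degrees by at most
$e_1+\ldots+e_{j-1}$. An element of order $a\geq2$ has a partial
derivative of order $a-1$. After fewer than $\ell$ steps we pass from
$F_i$ to a polynomial $G_j$ of order one in $\bar A$, with
$e_j\leq m_j+\ell(e_1+\ldots+e_{j-1})$. This gives the required bound.

The differentials of the $G_j$ define a map
$\cN\to\bigoplus\cO_X(e_j)$ which is an isomorphism on a dense open set
$U$. Let $X_0$ be a general linear section of dimension $r-1$. The
bundle $\cN\boxtimes\cO(1)$ on $X_0\times\bP^1$ is globally generated.
A general section has $\deg c_{r-1}(\cN)$ simple zeros, all lying over
$U$. They are isolated zeros of the induced section of
$\bigoplus\cO(e_j,1)$. The number of these is at most the top Chern
number of this ample bundle [Fu, 12.2]. Thus
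$$\deg c_{r-1}(\cN)\ \leq\ d\sum_j\prod_{i\neq j}e_i\ \leq\
r(1+\ell)^{r^2}\,d\,m_2\cdots m_r\ .$$
Finally $m_2\cdots m_r\leq\ell d/m_1$ and $m_1\geq s(X)$.
$\hfill\Box$
\bigskip

{\bf Corollary 2.7 :} {\it Let $n\geq r$, $t\geq1$ and
$g\in H^0(\cO_X(t))$. Give weight $1$ to $x_0,\ldots,x_N$ and weight
$t$ to $y$. There is a non-zero weighted homogeneous polynomial
$F(x,y)$ of degree at most $K_{N+1}t$ such that $F(x,g)=0$ on $X$.}
\medskip

{\it Proof:} We may add a general form to $g$, and so assume that its
divisor is smooth. Then
$$X'=\{(x:z)\ \vert\ x\in X,\ z^t=g(x)\}\ \subset\ \bP^{N+1}$$
is smooth and connected, of codimension $r+1$ and degree $td$. It is a
divisor of class $tH$ in the cone over $X$ and misses the vertex. So
its normal bundle $\cN'$ is an extension of the pull-back of $\cN$ by
$\cO(t)$. The self-intersection formula
\begin{equation}
c_r(\cN)=dH^r
\end{equation}
gives
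$$\deg c_r(\cN')=td^2+t^2\deg c_{r-1}(\cN)\ \geq\ td^2\ .$$
Lemma 2.6 for $X'$ now shows that $s(X')\leq K_{N+1}t$. Write an
equation of that degree as $\sum_{a=0}^{t-1}z^aF_a(x,z^t)$. Each summand
vanishes on $X'$, since $X'$ is stable under multiplication of $z$ by
$t$-th roots of unity. Any non-zero $F_a$ has the required property.
$\hfill\Box$

\section{Proof of the theorem 2.2}

We shall differentiate a section which is not a form and estimate the
polar divisor of its derivatives from both sides. Each estimate needs a
lemma. We use freely that the Chern and Segre classes of a globally
generated bundle have non-negative degree on effective cycles
[Fu, 12.1].
\medskip

{\bf Lemma 3.1 :} {\it Let $V$ be a globally generated bundle of rank
$r\geq2$ on an irreducible variety $Y\subset\bP^N$ of dimension at
least $r$. If there is a non-zero map from $V$ to a line bundle $M$,
then
$$\deg c_r(V)\leq\deg\bigl(c_{r-1}(V)M\bigr)\ .$$}

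{\it Proof:} After passing to a suitable resolution of $Y$, the image
of $V$ is a line bundle $M'$. As $M-M'$ is effective, it is enough to
treat $M'$. With $V'=\ker(V\to M')$ we have
$$c_{r-1}(V)M'-c_r(V)=c_{r-2}(V')M'^2\ .$$
Take two general sections of $V$. Their images in $M'$ vanish together
on a smooth subvariety of class $M'^2$, on which they become sections
of $V'$. For two vectors in a fibre of $V$, to lie in $V'$ and to be
dependent is a condition of codimension $r$. Since $V$ is globally
generated, the locus where our sections satisfy it is empty or has
codimension $r$. It supports an effective cycle of class
$c_{r-2}(V')M'^2$.
$\hfill\Box$
\bigskip

Put $E=\cN(-1)$. This is the quotient of $\cO_X^{N+1}$ by the bundle
$\widehat T$ of tangent spaces to the cone over $X$. In particular $E$
is globally generated. The next lemma says that the number given by
the double point formula [Fu, 9.3] remains non-negative for a divisor
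which is singular or non-reduced.
\medskip

{\bf Lemma 3.2 :} {\it Let $R$ be an effective divisor on $X$, and let
$1\leq j\leq n-1$. Then
$$\deg\bigl(c_j(E)R\bigr)+\sum_{i=0}^{j-1}\deg\bigl(c_i(E)R^2\bigr)
\ \leq\ (\deg R)^2\ .$$}

{\it Proof:} By taking a general linear section we may assume that
$n=j+1$. Let $B$ be the blow-up of the diagonal in $X\times X$, with
exceptional divisor $\Delta$. Indices $1,2$ denote pull-back from the
two factors. A line bundle $M$ on $X$ gives a rank two bundle
$$M^{[2]}=\ker\bigl(M_1\oplus M_2\to M|_\Delta\bigr)$$
on $B$, with Chern roots $M_1$ and $M_2-\Delta$. Sections of $M$ induce
sections of $M^{[2]}$.

The section of $\cO(R)^{[2]}$ induced by an equation of $R$ vanishes
only on the inverse image of $R\times R$. This set has codimension two
in $B$, both inside and outside $\Delta$. Hence $R_1(R_2-\Delta)$ is an
effective class. Since $H$ is very ample, $\cO(1)^{[2]}$ is globally
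generated. Multiplying by its Segre class we get
\begin{equation}
R_1(R_2-\Delta)\sum_{a+b=2j}H_1^a(H_2-\Delta)^b\ \geq\ 0\ .
\end{equation}

Expand in powers of $\xi=-\Delta$. The constant term is $(\deg R)^2$.
For $k\geq1$ the class $\xi^k$ pushes forward to
$-[c(T_X)^{-1}]_{k-j-1}$ on the diagonal [Fu, 4.2], where brackets
denote the component of the given codimension. On the diagonal the
polynomial in (4) becomes
$$R(R+\xi)\,\frac{(H+\xi)^{2j+1}-H^{2j+1}}{\xi}\ .$$
So the left side of (4) equals
$$(\deg R)^2-R\,\bigl[(1+R)(1+H)^{2j+1}c(T_X)^{-1}\bigr]_j\ .$$
The bracket is $c_j(W)$ for the virtual bundle
$W=\cO(R)+\cO(1)^{2j+1}-\cO-T_X$, which has rank $j$. The Euler
sequence gives $c(W(-1))=(1+R-H)\,c(E)$. Therefore
$$c_j(W)=\sum_{i=0}^jc_i(W(-1))H^{j-i}
=c_j(E)+R\sum_{i=0}^{j-1}c_i(E)H^{j-1-i}\ ,$$
which proves the lemma.
$\hfill\Box$
\bigskip

We turn to the theorem itself. Let $n>r$, $s=s(X)$ and
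$K=\max(1,K_N,K_{N+1})$. We may suppose that $t$ is the least integer
for which $X$ is not $t$-normal, and that $s>Kt$. Choose
$g\in H^0(\cO_X(t))$ which is not a form.

Let $F(x,y)$ be a non-zero weighted homogeneous polynomial with
$F(x,g)=0$ on $X$, of least possible degree $\sigma$. By corollary 2.7,
$\sigma\leq Kt<s$. So $F$ involves $y$. By minimality,
$$\phi=\frac{\partial F}{\partial y}(x,g)\in H^0(\cO_X(\sigma-t))$$
is not zero. Define rational sections of $\cO_X(t-1)$ by
$$g_i=-\phi^{-1}\,\frac{\partial F}{\partial x_i}(x,g)\ ,
\qquad 0\leq i\leq N\ .$$
Differentiating $F(x,g)=0$ on the cone over $X$ gives
\begin{equation}
dg=\sum_i g_i\,dx_i\quad\hbox{on }\widehat T\ ,
\qquad\hbox{hence}\qquad tg=\sum_i x_ig_i\ .
\end{equation}

Let $R$ be the least effective divisor such that all $g_i$ are regular
sections of $\cO_X(L)$, where
$$L=(t-1)H+R\ .$$
If $R$ were zero, the $g_i$ would be forms by the choice of $t$, and so
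would $g$ by (5). Thus $\rho=\deg R$ is positive. The obstruction to
choosing regular $g_i$ in (5) lies in $H^1(\cN^*(t))$, the kind of
group treated by vanishing theorems in [PLS] and [Ein]. We work with
$R$ instead, through three properties.
\medskip

(a) The class $(\sigma-t)H-R$ is effective, because $R$ is contained in
the divisor of $\phi$.
\smallskip

(b) For every prime divisor $Y$ of $X$ the class $L\cdot Y$ is
effective. Indeed, $\cO_X(L)$ has a section which does not vanish
identically on $Y$. If $Y$ is a component of $R$, take a suitable
$g_i$. Otherwise take an equation of $R$ times a general form of degree
$t-1$.
\smallskip

(c) For every component $Y$ of $R$ there is a non-zero map
$\cN|_Y\to\cO_Y(L+H)$. To see this, consider the map
$\cO_X^{N+1}\to\cO_X(L)$ given by the $g_i$. Its restriction to $Y$ is
not zero. By (5) it sends $\widehat T$ into the subsheaf
$\cO_X(L-R)$. So its restriction to $Y$ factors through $E|_Y$.
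\bigskip

The upper estimate for $\rho$ comes from (c). The components of $R$
have dimension $n-1\geq r$, so lemma 3.1 applies to each of them. We
add the resulting inequalities with their multiplicities and use (3):
\begin{align*}
d\rho=\deg\bigl(c_r(\cN)R\bigr)
&\leq\deg\bigl(c_{r-1}(\cN)(L+H)R\bigr)\\
&\leq(\sigma-t)\deg\bigl(c_{r-1}(\cN)(L+H)\bigr)\\
&\leq\sigma^2\deg c_{r-1}(\cN)\ .
\end{align*}
The second inequality holds by (a) and (b). The third holds because
$\sigma H-(L+H)$ is effective by (a). Lemma 2.6 now gives
\begin{equation}
\rho\leq K^3t^2\,\frac ds\ .
\end{equation}

The lower estimate comes from (b). For $0\leq j\leq r$ put
$$u_j=\sum_{i=0}^j\deg\bigl(c_i(E)R\bigr)\ .$$
Then $u_0=\rho$. Since $E$ has rank $r$ and $\cN=E(1)$, we also have
$$u_r=\deg\bigl(c_r(\cN)R\bigr)=d\rho\ .$$
As $L\cdot R$ is effective,
$$\deg\bigl(c_i(E)R^2\bigr)\geq-(t-1)\deg\bigl(c_i(E)R\bigr)
\qquad\hbox{for } i\leq n-2\ .$$
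For $1\leq j\leq r$, lemma 3.2 therefore yields
$u_j-u_{j-1}-(t-1)u_{j-1}\leq\rho^2$, that is,
$$u_j\leq\rho^2+t\,u_{j-1}\ .$$
We iterate this and divide by $\rho>0$:
\begin{equation}
d\ \leq\ t^r+(1+t+\ldots+t^{r-1})\,\rho\ \leq\ t^r+r\,t^{r-1}\rho\ .
\end{equation}

Insert (6) in (7) and multiply by $s/d$. Since $s\leq d$, we find
$$s\ \leq\ t^r+rK^3t^{r+1}\ .$$
This proves theorem 2.2 with $C_N=1+NK^3$, and with it theorem 2.1.
$\hfill\Box$
\bigskip

Remarks: The hypothesis $n>r$ is what allows us to restrict (3) to a
divisor. The proof gives nothing for surfaces in $\bP^4$.
\medskip

We have not computed the constants. For $t=2$, theorem 2.1 leaves
finitely many families to be examined in the conjecture of Peskine and
Van de Ven, but it does not identify them. Nor do we claim that the
exponents are optimal: remark 2.3 only shows that they cannot be less
than $2$ in theorem 2.1, or less than $1$ in theorem 2.2.
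\bigskip

{\bf References.}

\begin{itemize}

\item{[A-O]} A. Alzati, G. Ottaviani, {\it A linear bound on the
$t$-normality of codimension two subvarieties of $\bP^n$}, J. reine
angew. Math. {\bf 409} (1990), 35-40.

\item{[Br]} C. Brandigi, {\it On quadratic and higher normality of
small codimension projective varieties}, arXiv:math/0002140.

\item{[C-P]} M. Chardin, P. Philippon, {\it R\'egularit\'e et
interpolation}, J. Algebraic Geom. {\bf 8} (1999), 471-481.

\item{[DMS]} P. De Poi, E. Mezzetti, J.C. Sierra, {\it On the quadratic
normality and the triple curve of three dimensional subvarieties of
$\bP^5$}, arXiv:0811.1515.

\item{[Ein]} L. Ein, {\it Vanishing theorems for varieties of low
codimension}, Lecture Notes in Math. {\bf 1311} (1988), 71-75.

\item{[EFG]} Ph. Ellia, D. Franco, L. Gruson, {\it Smooth divisors of
projective hypersurfaces}, Comment. Math. Helv. {\bf 83} (2008);
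numbering as in arXiv:math/0507409.

\item{[E-P]} G. Ellingsrud, Ch. Peskine, {\it Sur les surfaces lisses
de $\bP^4$}, Invent. Math. {\bf 95} (1989), 1-11.

\item{[Fu]} W. Fulton, {\it Intersection Theory}, 2nd ed., Springer,
1998.

\item{[G-P]} L. Gruson, Ch. Peskine, {\it Genre des courbes de l'espace
projectif}, Lecture Notes in Math. {\bf 687} (1978), 31-59.

\item{[Ha]} R. Hartshorne, {\it Varieties of small codimension in
projective space}, Bull. Amer. Math. Soc. {\bf 80} (1974), 1017-1032.

\item{[Kw]} S. Kwak, {\it Castelnuovo-Mumford regularity of smooth
threefolds in $\bP^5$}, arXiv:math/9802020.

\item{[PLS]} Th. Peternell, J. Le Potier, M. Schneider, {\it Vanishing
theorems, linear and quadratic normality}, Invent. Math. {\bf 87}
(1987), 573-586.

\item{[Ra]} Z. Ran, {\it Syst\`emes lin\'eaires complets de sections
hypersurfaces sur les vari\'et\'es projectives de codimension 2},
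C. R. Acad. Sci. Paris {\bf 298} (1984).

\item{[Wa]} M.N. Walsh, {\it The polynomial method over varieties},
Invent. Math. {\bf 222} (2020); numbering as in arXiv:1811.07865.

\item{[Za]} F.L. Zak, {\it Tangents and secants of algebraic
varieties}, Transl. Math. Monographs {\bf 127}, Amer. Math. Soc., 1993.

\end{itemize}

\end{document}
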